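# Dynamical determinants and resonances of piecewise hyperbolic maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T$ be a piecewise $C^{1+\alpha}$ hyperbolic map, in any dimension, and let $\mathcal L$ be the transfer operator of a piecewise Hölder weight. We define a number $\rho_*$ from the topological pressure and the pressure carried by the discontinuities. For each $\rho>\rho_*$ we construct a Banach space of distributions on which $\mathcal L$ has essential spectral radius at most $\rho$ and satisfies a trace formula. It follows that the dynamical determinant is holomorphic in the whole disc $|z|<1/\rho_*$, where its zeroes are the inverse resonances, with multiplicity. No bunching or Markov property is assumed. We apply this to Ruelle zeta functions, to the Perron–Frobenius operator, and to the periodic points of Lozi maps.

## 1. Introduction

Our purpose is to show that the resonances of a hyperbolic map with discontinuities can be read off its periodic orbits.

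Let $T$ be a piecewise hyperbolic map of a compact manifold $M$, with $C^{1+\alpha}$ branches $T_i$ on open sets $O_i$ (Definition 3.1). Let $g$ be a weight which is $C^\alpha$ on each $O_i$. The transfer operator is
$$\mathcal L\varphi=\sum_i(1_{O_i}\,g\,\varphi)\circ T_i^{-1},\tag{1}$$
and the dynamical determinant is
$$d_g(z)=\exp\Big(-\sum_{n\ge1}\frac{z^n}{n}\sum_{T^nx=x}\frac{g(T^{n-1}x)\cdots g(x)}{|\det(\mathrm{id}-DT_x^{-n})|}\Big).\tag{2}$$
The inner sum runs over the periodic orbits contained in $\bigcup O_i$. For matrix weights, the numerator is replaced by its trace.

For Anosov diffeomorphisms, the zeroes of $d_g$ in a large disc are the inverse eigenvalues of $\mathcal L$ on anisotropic Banach spaces [Ki, LT, BT]. One of Baladi's reasons for introducing the spaces $\mathcal U^{t,s}_p$ in [Ba1] was the hope of extending this to piecewise hyperbolic maps in any dimension, under a hypothesis expressed by a pressure on the boundary. In 2023, Baladi and Castorrini [BC] knew of no result linking zeta functions and transfer operators for piecewise hyperbolic maps. We know of none since, even on surfaces.

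Theorem 4.1 establishes this link. Let $\chi_u$ and $\chi_s$ be the weakest rates of expansion and contraction, and put
$$\chi=\frac{\chi_u\chi_s}{\chi_u+\chi_s}.$$
Let $P$ be the pressure of $\log|g\det DT|_{E^s}|$. Suppose that the orbits issued from the discontinuities have pressure at most $P-\beta\chi_u$, in the sense of Definition 3.4. Then $d_g$ is holomorphic in the disc of radius $1/\rho_*$, where
$$\rho_*=\exp\big(P-\min\{\alpha,\beta\}\,\chi\big),$$
and its zeroes there are the inverse resonances. Thus the discontinuities cost as much as a weight of Hölder exponent $\beta$. There are three applications.

- For a Hölder potential with small boundary pressure, the Ruelle zeta function extends meromorphically beyond its disc of convergence. The weighted sums over periodic points have an expansion with exponentially smaller error (Corollary 5.2).
- For the Perron–Frobenius operator, $\rho_*<1$ as soon as the discontinuities are transversal to the unstable cones and expansion dominates complexity (Corollary 5.4).
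- For every Lozi map with $0<|b|<1$, $a>1+|b|$ and exponentially many periodic points, the Artin–Mazur zeta function extends meromorphically to an explicit larger disc. This disc tends to the unit disc as $b\to0$ (Corollary 5.5).

The branches have bounded derivatives, so billiards are not covered. Our Banach space is not $\mathcal U^{t,s}_p$, but the resonances do not depend on the space (Remark 3.7).

Section 2 reviews earlier work. Section 3 defines the pressures and the space. Section 4 contains the main theorem, which rests on Lemma 4.2 and on the counting Sublemma 4.3. The applications are in Section 5. Appendix A lists the standard facts on hyperbolicity that we use.

## 2. A short tour of determinants and zeta functions

### 2.1. Smooth hyperbolic maps

Kitaev [Ki] continued $d_g$ for diffeomorphisms of finite smoothness. Liverani and Tsujii [LT] gave a spectral interpretation in a smaller disc, using mollifiers. Baladi and Tsujii [BT] obtained the full disc by the kneading method. They split $\mathcal L$ into a part with a nuclear power and a part whose powers have small norms and small flat traces.

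**Limitations.** The splitting sorts frequencies by cones, and multiplication by a characteristic function does not respect cones [Ba1, Appendix A].

### 2.2. Piecewise expanding maps

The one-dimensional theory is due to Milnor and Thurston [MT] and to Baladi and Keller [BK]. Buzzi and Keller [BuK] treated piecewise affine expanding maps in any dimension. Small boundary pressure appears in [BPS, BS], and in the spectral bounds of [BC].

**Limitations.** The results on zeta functions use one-sided structures, such as kneading sequences or Markov extensions built from images of cylinders. With a contracting direction, the image of a cylinder remembers its whole past.

### 2.3. Piecewise hyperbolic maps

Young [Y] and Chernov [Ch] proved exponential mixing with towers. Quasi-compactness is known on surfaces [DL] and under regularity or bunching assumptions on the stable direction [BG1, BG2]. A multiplier theorem for the spaces $\mathcal U^{t,s}_p$ is proved in [Ba2]. On surfaces, measures of maximal entropy and the growth of periodic points are studied in [Bu, De].

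**Limitations.** None of these works gives a trace formula. The difficulty is that a periodic orbit may pass arbitrarily close to a discontinuity.

## 3. A space built from high-frequency words

### 3.1. Motivation

Let $\mathbb S$ average a function over small displacements, and let $\mathbb H=\mathrm{id}-\mathbb S$. Then $\mathcal L^N=\mathbb S\mathcal L^N+\mathbb H\mathcal L^N$ is a kneading decomposition whose first term is nuclear. Everything therefore depends on the products $\mathbb H\mathcal L^N\cdots\mathbb H\mathcal L^N$.

By shadowing, such a product is a mixed finite difference of the weight of an orbit with respect to the displacements. A displacement made many steps away has an exponentially small effect, unless the orbit passes exponentially close to a discontinuity. In that case the past of the orbit restricts its future, and pressure is lost.

We organise this dichotomy by a cluster expansion, a tool of statistical mechanics used for smooth dynamics in [BKu]. The algebra of the kneading decomposition follows [BT]. Atomic spaces were used for transfer operators of expanding maps in [AS].

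### 3.2. Maps, weights and pressures

Let $M$ be a compact $C^\infty$ Riemannian manifold and let $0<\alpha\le1$. The $C^\alpha$ norm is the supremum plus the Hölder constant (the Lipschitz constant if $\alpha=1$). We write $\langle\varphi,\psi\rangle=\int\varphi\cdot\psi\,d\mathrm{vol}$.

**Definition 3.1 (Piecewise hyperbolic maps).** We are given finitely many disjoint open sets $O_i\subset M$, and $C^{1+\alpha}$ diffeomorphisms $T_i$ from neighbourhoods of $\overline O_i$ onto open subsets of $M$. We are also given a smooth splitting $TM=E^+\oplus E^-$, of dimensions $d_u,d_s\ge1$, and cones
$$\mathbf C^u=\{|v_-|\le a_u|v_+|\},\qquad \mathbf C^s=\{|v_+|\le a_s|v_-|\},\qquad a_ua_s<1 .$$
We assume the following, for some continuous norm on $TM$. Each $DT_i$ maps $\mathbf C^u\setminus0$ into the interior of $\mathbf C^u$, expanding by more than $\lambda_u=e^{\chi_u}>1$. Each $DT_i^{-1}$ does the same for $\mathbf C^s$, expanding by more than $\lambda_s^{-1}=e^{\chi_s}>1$. We set $T=T_i$ on $O_i$, and $\partial=\bigcup\partial O_i$.

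The map need not be injective, and the $O_i$ need not cover $M$. The weight is given by $C^\alpha$ functions $g_i$ on neighbourhoods of $\overline O_i$, with values in $D\times D$ complex matrices. We put
$$\vartheta=\chi_u/\chi_s,\qquad\text{so that}\qquad\lambda_s^{\vartheta}=\lambda_u^{-1},\qquad\chi_u=(1+\vartheta)\chi .$$

Choose finitely many smooth vector fields $X_l$ spanning every tangent space, and let $\tau_\xi$ be the time-one map of $\sum\xi_lX_l$. Fix a small $r_0>0$, depending on $T$. For $|\xi|\le r_0$ the maps $\tau_\xi T_i$ still satisfy the cone conditions.

A *stable plane* is a $d_s$-dimensional subspace of $\mathbf C^s$, and similarly for unstable planes. Fix a finite atlas in which horizontal planes lie inside $\mathbf C^u$ and vertical planes lie inside $\mathbf C^s$. An *unstable disc* is a ball of radius at most $r_0$ in the image of a horizontal plaque under finitely many maps $\tau_\xi T_i$. Unstable discs are uniformly $C^{1+\alpha}$.

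**Definition 3.2 (Chains).** A *chain* $\gamma$ of length $n$ consists of an itinerary $i_0,\dots,i_{n-1}$, *kicks* $\xi_1,\dots,\xi_n$ of size at most $r_0$, and points
$$x_{j+1}=\tau_{\xi_{j+1}}T_{i_j}x_j,\qquad d(x_j,O_{i_j})\le r_0 .$$
It is an *orbit* if all kicks vanish, *regular* if $x_j\in O_{i_j}$ for all $j<n$, and *closed* if $x_n=x_0$. Two chains are *$r$-close* if they have the same itinerary and $d(x_j,x_j')\le r$ for all $j$. A family is *$r$-separated* if no two of its members are $r$-close.

Let $D_\gamma$ be the derivative of the composition along $\gamma$, and let $g(\gamma)=g_{i_{n-1}}(x_{n-1})\cdots g_{i_0}(x_0)$. Pull back a stable plane $E_n$ at $x_n$ (by default $E^-$) to planes $E_j$ at $x_j$. Let $J^s(\gamma)$ be the Jacobian of $D_\gamma$ on $E_0$.

**Definition 3.3 (Pressure).** A *potential* $f$ is a family of real Hölder functions $f_i(x,E)$ of a point near $\overline O_i$ and a stable plane. Put
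$$w(\gamma)=\exp\sum_{j<n}f_{i_j}(x_j,E_j),\qquad P=\limsup_{n\to\infty}\frac1n\log\sup_{\mathcal G}\sum_{\gamma\in\mathcal G}w(\gamma),$$
where $\mathcal G$ ranges over the $r$-separated families of regular orbits of length $n$. By (A1) and (A2), $P$ does not depend on $r\le r_0$. We say that $f$ *dominates* $g$ if $\|g(\gamma)\|J^s(\gamma)\le Cw(\gamma)$ for all regular orbits.

For a scalar weight which does not vanish, the natural choice is $f=\log|g\det DT|_E|$. Any weight is dominated by $\log\big((\|g\|+\epsilon)|\det DT|_E|\big)$.

An *$(N,\epsilon)$-schedule* is a set of marked times, at least $N$ apart, together with kicks of size at most $\epsilon$ which vanish at unmarked times. A chain is *admissible* if it has these kicks and each of the pieces into which the marks cut it is $\epsilon$-close to a regular orbit. Set
$$Z_k(t)=\sup_{W,\ \text{schedule}}\ \sum_{i_0,\dots,i_{k-1}}\int w(\gamma)\,J^u(\gamma)\,d\mathrm{vol}_W(x).\tag{3}$$
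Here $W$ is an unstable disc, $\gamma$ is the chain starting at $x$ with the given itinerary and kicks, and $J^u$ is the Jacobian of $D_\gamma$ on $T_xW$. The integral is over those $x\in W$ for which $d(x,\partial)\le t$ and $\gamma$ is admissible.

**Definition 3.4 (Boundary bounds).** A pair of real numbers $(p,\beta)$, with $p\ge P$ and $0<\beta\le1$, is a *boundary bound* if for each $\eta>0$ there are $N$, $\epsilon$, $C$ such that
$$Z_k(t)\le Ce^{(p+\eta)k}\,t^\beta\qquad\text{for all }k\ge0,\ \ 0<t\le\lambda_u^{-k}.\tag{4}$$
We then put
$$\rho_*=\exp\big(p-\min\{\alpha,\beta\}\chi\big).$$
The potential has *small boundary pressure* if $(P,\beta)$ is a boundary bound for some $\beta$.

Taking $t=\lambda_u^{-k}$, we see that orbits issued from $\partial$ have pressure at most $p-\beta\chi_u$. Proposition 5.3 gives criteria for (4) which involve neither kicks nor schedules.

### 3.3. Definition of the space

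Let $K_\xi\varphi=\varphi\circ\tau_\xi^{-1}$, and let $\nu_\delta$ be a smooth probability density supported in $|\xi|\le\delta$. Put
$$\mathbb S_\delta=\int K_\xi\,d\nu_\delta(\xi).$$
This operator has a $C^\infty$ kernel, because $\xi\mapsto\tau_\xi^{-1}x$ is a submersion.

Fix $\rho>\rho_*$, and take $N$ and $\delta$ from Lemma 4.2 below. Write $\mathbb S=\mathbb S_\delta$ and $\mathbb H=\mathrm{id}-\mathbb S$. The symbol $\mathcal L^{[n]}$ stands for any product $\theta_n\mathcal L\cdots\theta_1\mathcal L$, where the $\theta_j$ are scalar functions with $\|\theta_j\|_{C^\alpha}\le1$.

**Definition 3.5 (The space $\mathcal B$).** A *word* is either an operator $\mathcal L^{[n]}$ with $0\le n\le2N$, or a product
$$H=\mathcal L^{[n_m]}\,\mathbb H\cdots\mathbb H\,\mathcal L^{[n_0]},\qquad N\le n_c\le2N .$$
Its length $|H|$ is the number of factors $\mathcal L$. The space $\mathcal B$ consists of the $\mathbb C^D$-valued distributions $u=\sum_kH_k\varphi_k$, where the $H_k$ are words, for which
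$$\|u\|_{\mathcal B}=\inf\sum_k\rho^{|H_k|}\|\varphi_k\|_{C^\alpha}<\infty .$$
The infimum is taken over all such representations.

### 3.4. Comments on the definitions

**Remark 3.6 (Size of $\rho_*$).** If $\partial$ is empty we may take $\beta=1$. Then $\rho_*$ is the minimum of $e^P\max\{\lambda_u^{-t},\lambda_s^{v}\}$ over $t+v=\alpha$. This is the bound of [BT], with Lyapunov exponents replaced by the weakest rates.

**Remark 3.7 (Other spaces).** Let $\mathcal B'$ be a Banach space, continuously embedded in the distributions, in which $C^\infty$ is dense. Suppose that $\mathcal L$ is bounded on $\mathcal B'$, that $\mathcal L^n\varphi$ has its usual meaning for smooth $\varphi$, and that the essential spectral radius is $\rho'$. By density, part (d) of Theorem 4.1 holds on $\mathcal B'$ for $|\lambda|>\rho'$. So the eigenvalues on $\mathcal B'$ of modulus greater than $\max\{\rho_*,\rho'\}$ are also the inverse zeroes of $d_g$, with multiplicity.

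## 4. The trace formula

Consider a product $A$ of operators $\theta\mathcal L$ and $K_\xi$ with small kicks. Absorbing the functions $\theta$ into the weight, we define the *flat trace*
$$\operatorname{tr}^\flat A=\sum_\gamma\frac{\operatorname{tr}g(\gamma)}{|\det(\mathrm{id}-D_\gamma^{-1})|},$$
where $\gamma$ runs over the regular closed chains with the length and kicks prescribed by $A$. The flat trace is invariant under cyclic permutation of the factors. We extend it linearly to sums and to averages over the kicks.

**Theorem 4.1 (Spectrum, traces and determinant).** *Let $T$ be piecewise hyperbolic, let $f$ dominate $g$, and let $(p,\beta)$ be a boundary bound. Let $\rho>\rho_*$.*

*(a) $\mathcal B$ is a Banach space of distributions containing $C^\alpha$. The operator $\mathcal L$ and multiplication by $C^\alpha$ functions are bounded on $\mathcal B$. The essential spectral radius of $\mathcal L$ is at most $\rho$.*

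*(b) Let $\rho'>\rho$ be different from the moduli of the eigenvalues, and let $\Pi$ be the spectral projector for $|\lambda|>\rho'$. For scalar $\theta\in C^\alpha$,*
$$\operatorname{tr}^\flat(\theta\mathcal L^n)=\operatorname{tr}(\theta\mathcal L^n\Pi)+O\big(\rho'^{\,n}\|\theta\|_{C^\alpha}\big).$$

*(c) The determinant $d_g$ is holomorphic in $|z|<1/\rho_*$. For $|\lambda|>\rho$, its order of vanishing at $1/\lambda$ is the algebraic multiplicity of $\lambda$ as an eigenvalue of $\mathcal L$ on $\mathcal B$.*

*(d) For $|\lambda|>\rho$, the generalised eigenspace of $\lambda$ is spanned by the coefficients of the polar parts at $1/\lambda$ of the series $\sum z^n\mathcal L^n\varphi$, with $\varphi\in C^\infty$. In particular, the zeroes of $d_g$ are exactly the poles of the correlation series $\sum z^n\langle\mathcal L^n\varphi,\psi\rangle$, with $\varphi,\psi$ smooth.*

### 4.1. The high-frequency Lemma 4.2

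**Lemma 4.2 (High-frequency estimates).** *For each $\rho>\rho_*$ there are $N$, $\delta$, $C$ such that the following holds for all kicks $|\xi_c|\le\delta$. Write $n=\sum n_c$.*

*If $N\le n_c\le3N$ for $c<m$, and $1\le n_m\le3N$, then*
$$\big|\big\langle\mathcal L^{[n_m]}(1-K_{\xi_m})\cdots(1-K_{\xi_1})\mathcal L^{[n_0]}\varphi,\psi\big\rangle\big|\le C\rho^n\|\varphi\|_{C^\alpha}\|\psi\|_{C^\alpha}.\tag{5}$$
*If $N\le n_c\le3N$ for all $c$, then*
$$\big|\operatorname{tr}^\flat\big((1-K_{\xi_m})\mathcal L^{[n_m]}\cdots(1-K_{\xi_1})\mathcal L^{[n_1]}\big)\big|\le C\rho^n.\tag{6}$$

The proof is postponed to §4.3. We first deduce the theorem.

*Proof of Theorem 4.1.* **The space.** Averaging (5) over the kicks gives
$$|\langle H\varphi,\psi\rangle|\le C\rho^{|H|}\|\varphi\|_{C^\alpha}\|\psi\|_{C^\alpha}\tag{7}$$
for every word. So the series in Definition 3.5 converge as distributions. The space $\mathcal B$ is the quotient of an $\ell^1$ sum of copies of $C^\alpha$ by a closed subspace, and is therefore complete. By mollification and dominated convergence, $\langle u,\psi\rangle$ is well defined for $u\in\mathcal B$ and $\psi\in C^\alpha$.

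If $\|\theta\|_{C^\alpha}\le1$, the factor $\theta$ in $\theta H\varphi$ can be absorbed in $H$ or in $\varphi$. Hence multiplication by $C^\alpha$ functions is bounded.

Expanding the smooth kernel of $\mathbb S$ in eigenfunctions of the Laplacian, we get
$$\mathbb S=\sum_ke_k\langle\,\cdot\,,e_k'\rangle,\qquad\sum_k\|e_k\|_{C^\alpha}\|e_k'\|_{C^\alpha}<\infty.\tag{8}$$
So $\mathbb S$ is nuclear on $\mathcal B$.

**The operator.** Let $H$ and $H'$ be words. In $HH'$, two groups of factors $\mathcal L$ merge into one of length at most $4N$. If this length is at most $2N$, then $HH'$ is a word. Otherwise, insert $\mathrm{id}=\mathbb H+\mathbb S$ in the middle of the group. This gives
$$HH'=H_1\mathbb HH_2+H_1\mathbb SH_2,$$
where $H_1$, $H_2$ and $H_1\mathbb HH_2$ are words. By (7) and (8),
$$\|HH'\varphi\|_{\mathcal B}\le C\rho^{|H|+|H'|}\|\varphi\|_{C^\alpha}.\tag{9}$$

We define $\mathcal L$ on $\mathcal B$ term by term, and must check that the result is independent of the representation. Suppose that $\sum H_k\varphi_k=0$. For $\delta'\le\delta$, the series $\sum\mathbb S_{\delta'}H_k\varphi_k$ converges uniformly to zero. Hence
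$$\sum_k\langle\mathcal L\mathbb S_{\delta'}H_k\varphi_k,\psi\rangle=0 .$$
Write $\mathcal L\mathbb S_{\delta'}=\mathcal L-\mathcal L(\mathrm{id}-\mathbb S_{\delta'})$. By (5), the $k$-th term is $O(\rho^{|H_k|}\|\varphi_k\|_{C^\alpha})$, uniformly in $\delta'$. (For words of length at most $2N$ this is trivial.) As $\delta'\to0$ the term tends to $\langle\mathcal LH_k\varphi_k,\psi\rangle$, because $\mathcal L$ is bounded on $L^1$. So $\sum\mathcal LH_k\varphi_k=0$.

By (9), $\mathcal L$ is bounded, and every word satisfies $\|H\|_{\mathcal B\to\mathcal B}\le C\rho^{|H|}$.

**The kneading identity.** Let $\|\theta\|_{C^\alpha}\le1$ and $n=n_1+\dots+n_m$, with $N\le n_c\le2N$. Put
$$H_1=\mathcal L^{n_1-1}\theta\mathcal L,\qquad H_{c+1}=\mathcal L^{n_{c+1}}\mathbb HH_c,\qquad R_c=n_{c+1}+\dots+n_m .$$
Telescoping gives
$$\mathcal L^{n-1}\theta\mathcal L=\mathbb HH_m+\sum_{c=1}^m\mathcal L^{R_c}\mathbb SH_c.\tag{10}$$
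For $\theta=1$, the first term has norm $O(\rho^n)$ and the sum is compact. This proves (a).

Let $\Pi_\lambda$ be the spectral projector of an eigenvalue with $|\lambda|>\rho$. Let $V$ be the span of the vectors $\mathcal L^j\Pi_\lambda\varphi$, with $j\ge0$ and $\varphi$ smooth. By (10), $\mathcal L^n$ has norm $O(\rho^n)$ on $\Pi_\lambda\mathcal B/V$. So $V=\Pi_\lambda\mathcal B$, which is (d).

**Traces.** Let $A$ be a product of operators $\theta\mathcal L$ and $K_\xi$. It is a finite sum of operators $\varphi\mapsto a\cdot\varphi\circ F^{-1}$, with $a$ bounded and measurable and $F$ a local diffeomorphism. Let $S(\cdot,\cdot)$ be the kernel of $\mathbb S$. Apply the coarea formula to the two projections of
$$\{(x,\xi):\tau_\xi^{-1}F^{-1}x=x\}.$$
It shows that each term contributes $\int\operatorname{tr}a(x)\,S(F^{-1}x,x)\,d\mathrm{vol}(x)$ to $\int\operatorname{tr}^\flat(AK_\xi)\,d\nu_\delta$. By (8),
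$$\operatorname{tr}^\flat(A\mathbb S)=\sum_k\langle Ae_k,e_k'\rangle .$$
Taking flat traces in (10), and using cyclicity and (6), we obtain
$$\operatorname{tr}^\flat(\theta\mathcal L^n)=O(\rho^n)+\sum_c\sum_k\langle H_c\mathcal L^{R_c}e_k,e_k'\rangle .$$
Split $e_k=\Pi e_k+(\mathrm{id}-\Pi)e_k$. The second part contributes $O(\sum_c\rho^{n-R_c}\rho'^{\,R_c})=O(\rho'^{\,n})$. The first part contributes the finite-dimensional trace
$$\sum_c\operatorname{tr}(\Pi\mathcal L^{R_c}\mathbb SH_c\Pi)=\operatorname{tr}(\Pi\mathcal L^{n-1}\theta\mathcal L\Pi)-\operatorname{tr}(\Pi\mathbb HH_m\Pi)=\operatorname{tr}(\theta\mathcal L^n\Pi)+O(\rho^n).$$
This is (b).

With $\theta=1$, (b) shows that $d_g(z)$ is $\prod_{|\lambda|>\rho'}(1-\lambda z)$ times the exponential of a function holomorphic in $|z|<1/\rho'$. Since $\rho'$ and $\rho$ can be taken arbitrarily close to $\rho_*$, we get (c). ∎

### 4.2. Windows and the counting Sublemma 4.3

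The *window* with centre $j$ and level $k$ is the open interval $(j-\vartheta k,\,j+k)$, where $j$ and $k\ge0$ are integers. Its length is $k\chi_u/\chi$. By (A1), the behaviour of a chain on this window determines $x_j$ up to $O(\lambda_u^{-k})$.

**Sublemma 4.3 (Counting orbits which approach the boundary).** *For each $\eta>0$ there are $N_0$, $\epsilon_1$, $C_1$ with the following property. Mark $m$ times in $[0,n]$, at least $N_0$ apart. Let $\mathcal G$ be a family of orbits of length $n$ whose pieces between marks are $\epsilon_1$-close to regular orbits.*

*Take $q\ge0$ windows, with centres $j_a\in[0,n)$, levels $k_a$ and union $U$. For each $a$, fix kicks of size at most $\epsilon_1$ at the marks. Assume that every $\gamma\in\mathcal G$ is $\epsilon_1$-close to a chain $\gamma^a$ with these kicks such that*
$$d(x^a_{j_a},\partial)\le\tfrac12\lambda_u^{-k_a}.\tag{11}$$
*Then the bound*
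$$C_1^{\,m+q+1}\,e^{(p+\eta)n}\,e^{-\beta\chi|U|}\tag{12}$$
*holds for each of the following quantities.*

*(i) The sum $\sum_{\mathcal G}w$, if $\mathcal G$ is $r_0$-separated and $U\subset[0,n]$.*

*(ii) The sum $\sum_{\mathcal G}w$, if all $\gamma$ and $\gamma^a$ are closed. Here times, marks and $U$ are taken modulo $n$.*

*(iii) The integral $\int\sum_{\mathcal G_u}w\,du$, if $\mathcal G=\bigcup_u\mathcal G_u$ and, for $\gamma\in\mathcal G_u$, the chains $\gamma$ and $\gamma^a$ go from a fixed horizontal plaque to the vertical plaque of coordinate $u$ in a fixed chart. The endpoints are assumed to stay away from the edges of the plaques.*

### 4.3. Proofs of Lemma 4.2 and Sublemma 4.3

*Proof of Lemma 4.2.* The functions $\theta_j$ only replace $g$ by time-dependent weights with bounded $C^\alpha$ norms, which $f$ dominates with the same constant. We absorb them in $g$.

Fix $\eta$ with $\rho_*e^{2\eta}<\rho$. We shall take $N\ge N_0$ large and then $\delta$ small. Until the last line, constants $C$ do not depend on $N$ or $\delta$, while $C_N$ may depend on $N$. We may assume that $m\ge1$ and $\|\varphi\|_{C^\alpha}=\|\psi\|_{C^\alpha}=1$.

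Call *cuts* the $m$ times at which a factor $1-K_{\xi_c}$ acts. They divide time into *blocks*. We call (5) the open case and (6) the closed case. In the closed case, time is taken modulo $n$.

**Step 1: a mixed difference along each orbit.** Expand the operator as $\sum_\sigma(-1)^{|\sigma|}A_\sigma$, where $\sigma\in\{0,1\}^m$ and $A_\sigma$ has kicks $\sigma_c\xi_c$.

In the closed case, compute $J^s$ on the invariant stable plane of $D_\gamma$. Then
$$|\det(\mathrm{id}-D_\gamma^{-1})|^{-1}=J^s(\gamma)\big(1+O(\lambda_u^{-n}+\lambda_s^n)\big).\tag{13}$$

In the open case, use partitions of unity to localise $\varphi$ and $\psi$ well inside two charts. Let $y$ be the vertical coordinate of $x_0$ and $u$ the horizontal coordinate of $x_n$. Changing variables from $x_n$ to $(y,u)$ gives
$$\langle A_\sigma\varphi,\psi\rangle=\iint\sum_\gamma\psi(x_n)\cdot g(\gamma)\varphi(x_0)\,J^s(\gamma)\,h(x_0,E_0)\,h'(x_n)\,dy\,du .$$
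The sum is over the regular chains from the plaque $y$ to the plaque $u$. The plane $E_n$ is vertical, and $h$, $h'$ are fixed smooth positive functions.

Let $\mathcal G$ be the set of closed orbits whose blocks are $C_0\delta$-close to regular orbits. In the open case, take instead the orbits from plaque $y$ to plaque $u$ with this property and with endpoints within $C_0\delta$ of the supports. By (A3), each $\gamma\in\mathcal G$ has a continuation $\gamma(\sigma)$ with kicks $\sigma_c\xi_c$, which is $C\delta$-close to it. If $C_0$ is large, every chain contributing to $A_\sigma$ arises in this way exactly once.

For a block $B$, put
$$F_B(\sigma)=1_{\{\gamma(\sigma)\text{ is regular on }B\}}\;g(\gamma(\sigma)|_B)\;J^s(\gamma(\sigma)|_B),$$
where $J^s$ uses the stable planes of the whole chain $\gamma(\sigma)$. In the open case, include $\varphi h$ in the first factor and $\psi h'$ in the last. Domination and (A2) give
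$$\|F_B(\sigma)\|\le Cw(\gamma|_B).\tag{14}$$

By Sublemma 4.3(ii) with $q=0$, the error terms in (13) contribute at most $C^{m+1}e^{(p+\eta)n}(\lambda_u^{-n}+\lambda_s^n)$. This is acceptable for large $N$, because $\chi<\min\{\chi_u,\chi_s\}$. It remains to bound
$$\sum_{\gamma\in\mathcal G}\Big\|\sum_\sigma(-1)^{|\sigma|}\prod_BF_B(\sigma)\Big\|,\tag{15}$$
where the product is ordered in time. In the open case, (15) is to be integrated in $u$, uniformly in $y$.

**Step 2: the influence of distant cuts.** Let $b$ be the initial time of $B$, and let $I(B,k)$ be the window with centre $b$ and level $k$. It is empty for $k=0$. Obtain $\sigma^{B,k}$ from $\sigma$ by setting to zero the entries at the cuts outside $I(B,k)$. There is $k_{\max}\le Cn$ such that $\sigma^{B,k_{\max}}=\sigma$ for all $B$. Hence
$$F_B(\sigma)=\sum_{k=0}^{k_{\max}}F_{B,k}(\sigma),\qquad F_{B,0}=F_B(0),\qquad F_{B,k}(\sigma)=F_B(\sigma^{B,k})-F_B(\sigma^{B,k-1}).$$

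The chains $\gamma(\sigma^{B,k})$ and $\gamma(\sigma^{B,k-1})$ are $C\delta$-close, and they have the same kicks in $I(B,k-1)$. By (A1), at each time $l\ge b$ their points and kicks differ by at most $C\delta\lambda_u^{l-b-k}$. If the window extends past an end of the open chain, we use here that both chains lie on the same plaque at that end. By (A2), their stable planes on $B$ differ by at most $C_N(\delta\lambda_u^{-k})^\alpha$.

If both chains are regular on $B$, the two values of $F_B$ therefore differ by at most $C_N(\delta\lambda_u^{-k})^\alpha$. If exactly one is regular, then both come within $C_N\delta\lambda_u^{-k}$ of $\partial$ at some time of $B$.

Choose an integer $L=L(N)$ so large that, for every $j\in B$, the window with centre $j$ and level $k+L$ contains the $3N$-neighbourhood of $I(B,k)$. Note that $w(\gamma|_B)\ge1/C_N$. So if $\delta$ is small enough, then for all $k\ge1$,
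$$\|F_{B,k}(\sigma)\|\le Cw(\gamma|_B)\Big(\lambda_u^{-\alpha(k+L)}+\sum_{j\in B}1_{\{d(x_j(\sigma^{B,k}),\partial)\le\frac12\lambda_u^{-(k+L)}\}}\Big).\tag{16}$$

**Step 3: resummation.** Expand $\prod_BF_B$ as a sum over tuples $(k_B)$. Given a tuple, *select* the nonempty windows $I(B,k_B)$ which are maximal for inclusion. In the closed case, a window is compared with all translates of the others by $n\mathbb Z$. Distinct pairs $(B,k)$ with $k\ge1$ give distinct intervals, so there are no ties.

Fix the selected family. The tuples which produce it are those in which the window of each unselected block is empty or contained in a selected window. For each unselected $B$, this is a condition $0\le k_B\le\bar k_B$, independent of the other unselected blocks. The sum over these tuples is therefore the single ordered product
$$\prod_{B\text{ selected}}F_{B,k_B}(\sigma)\prod_{B\text{ unselected}}F_B(\sigma^{B,\bar k_B}).\tag{17}$$
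It depends only on the entries of $\sigma$ at cuts in the selected windows. So its alternating sum over $\sigma$ vanishes, unless the selected windows cover all the cuts.

Selected windows are not nested, so their levels satisfy $|k_B-k_{B'}|\le C|b-b'|$. A selected family is specified by its set of blocks, its first level, and the successive differences of levels. There are thus at most $n(CN)^{m+1}$ families.

**Step 4: conclusion.** Fix $\sigma$ and a selected family covering the cuts. Bound (17) by (14) and (16). For each selected block, choose one of the at most $3N+1$ terms in (16).

If the first term is chosen, call the block *smooth*, and attach to it the window with centre $b$ and level $k_B+L$. The factor gained is $e^{-\alpha\chi\ell}$, where $\ell$ is the length of this window. Otherwise call the block *singular*, and attach to it the window with centre $j$ and level $k_B+L$.

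The attached windows cover $[0,n]$, or the circle in the closed case. Let $U$ be the union of the singular ones. The smooth blocks then gain at least the factor $e^{-\alpha\chi\max\{n-|U|,0\}}$.

The orbits $\gamma$ which contribute satisfy (11) for each singular window, with $\gamma^a=\gamma(\sigma^{B,k_B})$. The kicks of this chain do not depend on $\gamma$. So part (ii) or (iii) of Sublemma 4.3 applies, with the cuts as marks and $q\le m+1$.

Summing over all choices, we bound (15), or its integral, by
$$n\,(CN)^{C(m+1)}\,e^{(p+\eta)n}\,e^{-\min\{\alpha,\beta\}\chi n}.$$
Since $m\le n/N$, this is at most $C_N\rho^n$ when $N$ is large. ∎

*Proof of Sublemma 4.3.* Take $N_0$ and $\epsilon_0$ for which (4) holds with the given $\eta$. Choose $r\ll\min\{\epsilon_0,r_0\}$, then $\epsilon_1\ll r$, and a large integer $k_0$. Constants may depend on these choices.

**Step 1: disjoint intervals.** Let $A$ be the union of the forward parts $[j_a,j_a+k_a)$ of the windows. Let $J$ be a component of $A$. Every window whose forward part lies in $J$ is contained in the interval obtained by extending $J$ to the left by $\vartheta|J|$. As in the rising sun lemma, this gives
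$$|U|\le(1+\vartheta)|A|.$$
The inequality is trivial if $A$ is the whole circle.

Discard the forward parts contained in others, and stop each remaining one when the next begins. This partitions $A$ into at most $q$ intervals $[j_a,j_a+k_a)$. The new levels are no larger than the old ones, so (11) still holds. In case (i) we have
$$\vartheta k_a\le j_a\le n-k_a.\tag{18}$$

In case (ii) we arrange (18) by the cycle lemma. Shorten the intervals, and $A$ with them, until $|A|=\lfloor|U|/(1+\vartheta)\rfloor$. Lift $A$ periodically, and put
$$\Phi(t)=t-(1+\vartheta)\,|A\cap[0,t)|.$$
Then $\Phi(t+n)\ge\Phi(t)$. Move the origin to an integer minimising $\Phi$ on $[0,n)$, so that $\Phi(t)\ge0$ for all integers $t\ge0$. In particular $0\notin A$, so no interval straddles the origin. Also $\Phi(j_a+k_a)\ge0$ gives $j_a\ge\vartheta k_a$. Closed orbits are $r_0$-separated by (A1), so case (ii) reduces to case (i).

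In all cases $\lambda_u^{-\beta\sum k_a}\le Ce^{-\beta\chi|U|}$. We discard the intervals with $k_a<k_0$, at the cost of a constant for each. It remains to gain $\lambda_u^{-\beta k_a}$ on each of the others.

**Step 2: labels.** Call these intervals *singular stretches*. Cut the rest of $[0,n]$ at the marks into *ordinary stretches*, beginning with a stretch of length zero at time $0$. We give each $\gamma\in\mathcal G$ a label on each closed stretch, in chronological order.

On an ordinary stretch of length $\ell$, the label is an element $2r$-close to $\gamma$ of a fixed maximal $r$-separated family of regular orbits. (For $\ell=0$ we use an $r$-net of $M$.) These labels have total weight at most $Ce^{(p+\eta)\ell}$.

Now consider a singular stretch $[j,j+k]\subset[0,n]$, containing $m'$ marks. Let $\mathcal G'$ be the set of orbits with given earlier labels. Choose a maximal $r$-separated set $\mathcal N$ among their restrictions to the stretch, and label each orbit by an $r$-close element of $\mathcal N$. We claim that
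$$\sum_{\mathcal N}w\le C^{m'+1}e^{(p+\eta)k}\lambda_u^{-\beta k}.\tag{19}$$

The chains $\gamma^a$, for $\gamma\in\mathcal G'$, have the same kicks and are $5r$-close on $[0,j]$. By (A4) and (18), their points at time $j$ lie within $Cr\lambda_s^j\le Cr\lambda_u^{-k}$ of a single unstable disc $W$. In case (iii) they lie on $W$ itself, so that (18) is not needed.

Since $k\ge k_0$, (A5) attaches to each element of $\mathcal N$ a subset of $W$ with three properties:

- its chains are $r/4$-close to $\gamma^a$ on the stretch;
- its points lie within $Cr\lambda_u^{-k}\le\frac12\lambda_u^{-k}$ of $x^a_j$;
- its image at time $j+k$ is a disc of radius $r/C$.

By the first property, these chains are admissible, and the subsets are disjoint for a given itinerary. By the second property and (11), they start within $\lambda_u^{-k}$ of $\partial$. By the third property and (A2), the integral of $wJ^u$ over the subset is at least $C^{-m'-1}$ times the weight of the label. So $\sum_{\mathcal N}w\le C^{m'+1}Z_k(\lambda_u^{-k})$, and (4) gives (19).

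**Step 3: summation.** Two orbits with the same labels are $4r$-close. They therefore coincide if they belong to $\mathcal G$ in case (i), or to the same $\mathcal G_u$ in case (iii). By (A2), $w(\gamma)$ is at most $C^{m+q+1}$ times the product of the weights of its labels. Summing over the labels, from the last to the first, gives (12).

One situation remains. In case (iii), the last interval $[j,j+k)$ may extend beyond $n$. We then give no label on $[j,n]$. Given the earlier labels, the points $x_j^a$ lie on one disc $W$. The pair $(u,\gamma)$ is determined by $x^a_j$ and the itinerary after time $j$, and $du$ is comparable to $J^u\,d\mathrm{vol}_W$. Hence
$$\int\sum_{\gamma\in\mathcal G'\cap\mathcal G_u}w(\gamma|_{[j,n]})\,du\le C^{m'+1}Z_{n-j}(\lambda_u^{-k})\le C^{m'+2}e^{(p+\eta)(n-j)}\lambda_u^{-\beta k}.$$
Here (4) applies because $k\ge n-j$. This estimate replaces (19) for the last stretch. ∎

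## 5. Zeta functions and examples

### 5.1. The leading zero

Under small boundary pressure, the disc of Theorem 4.1 is strictly larger than the disc in which the periodic orbit sums converge. The proof adapts Katok's closing argument [Ka].

**Proposition 5.1 (Periodic orbits carry the pressure).** *If $f$ has small boundary pressure, then*
$$\limsup_{n\to\infty}\frac1n\log\sum_{\gamma}w(\gamma)=P,$$
*where $\gamma$ runs over the regular closed orbits of length $n$.*

*Proof.* Closed orbits are separated, so the limit superior is at most $P$. Suppose that it is smaller than some $P'<P$. Fix a small $\eta$ and then a large $L$. Let $\mathcal G$ be an $r_0$-separated family of regular orbits of length $n$.

For $\gamma\in\mathcal G$, let $U(\gamma)$ be the union of all windows contained in $[0,n]$, with centre $j$ and level $k\ge L$, such that $d(x_j,\partial)\le\frac12\lambda_u^{-k}$. A minimal subcover has at most $2n/L$ windows. It is determined by the two sets $\{j\}$ and $\{j+k\}$, so there are at most $e^{\eta n}$ possible subcovers when $L$ is large. By Sublemma 4.3(i), the orbits with $|U(\gamma)|\ge n/2$ have total weight $O(e^{(P+3\eta-\beta\chi/2)n})$.

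Consider one of the other orbits. Call an integer time *safe* if it lies outside $U(\gamma)$ and at distance at least $(1+\vartheta)L$ from $0$ and $n$. If $j<j'$ are safe, no window of the above kind contains $j$ or $j'$. Hence
$$d(x_l,\partial)\ge c_L\max\{\lambda_s^{l-j},\lambda_u^{l-j'}\},\qquad j\le l<j' .$$
If also $d(x_j,x_{j'})\le\delta'$, then (A3) and (A1) give a closed orbit which stays within $C\delta'(\lambda_s^{l-j}+\lambda_u^{l-j'})$ of $x_l$. For small $\delta'$, this closed orbit is regular.

Partition $M$ into $Q$ cells of diameter at most $\delta'$. Go from the first safe time to the last safe time in the same cell, then pass to the next safe time, and repeat. This produces at most $Q$ loops. For large $n$, their total length is at least $n/4$.

Label each loop by its closed orbit, and label the remaining intervals as ordinary stretches. These labels and the positions of the loops determine $\gamma$. So the orbits with $|U(\gamma)|<n/2$ have total weight
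$$O\big(n^{2Q}e^{(P'/4+3(P+\eta)/4)n}\big).$$
For small $\eta$, both bounds have exponential rate less than $P$. This contradicts the definition of $P$. ∎

**Corollary 5.2 (Ruelle zeta functions).** *Let the $f_i$ be $C^\alpha$ functions of $x$ alone, and let $(p,\beta)$ be a boundary bound. Put*
$$\zeta_f(z)=\exp\sum_{n\ge1}\frac{z^n}{n}\sum_\gamma w(\gamma),$$
*where $\gamma$ runs over the regular closed orbits of length $n$. Then $1/\zeta_f$ is holomorphic in $|z|<1/\rho_*$. For each $\rho>\rho_*$ there are finitely many $\lambda_j$, eigenvalues of a transfer operator on twisted $d_s$-forms, such that*
$$\sum_\gamma w(\gamma)=\sum_j\lambda_j^n+O(\rho^n).$$
*If $p=P$, then $e^{-P}<1/\rho_*$, and $e^{-P}$ is a pole of $\zeta_f$ of smallest modulus.*

*Proof.* We use differential forms, following Ruelle [Ru]. The set of stable planes at a point is connected, and each of them projects isomorphically to $E^-$. So $DT_i$ induces an isometry of the orientation line bundle $o$ of $E^-$. Let $g$ act on $\Lambda^{d_s}T^*M\otimes o$ by $e^f\Lambda^{d_s}(DT^{-1})^{tr}$ tensored with this isometry. Embed this bundle in a trivial one, and extend $g$ by zero.

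By the cone conditions, $\|\Lambda^{d_s}D_\gamma^{-1}\|J^s(\gamma)$ is bounded, so $f$ dominates $g$. For a closed orbit, the leading eigenvalue of $g(\gamma)$ is $w(\gamma)/J^s(\gamma)$. The other eigenvalues are smaller by a factor $O((\lambda_s/\lambda_u)^n)$. By (13),
$$\operatorname{tr}^\flat\mathcal L^n=\sum_\gamma w(\gamma)\big(1+O(\lambda_u^{-n}+\lambda_s^n)\big)=\sum_\gamma w(\gamma)+O(\rho_*^n).$$
Now apply Theorem 4.1. The last assertion follows from Proposition 5.1 and Pringsheim's theorem. ∎

### 5.2. Checking the boundary bound

We say that $\partial$ is *transversal* if it is contained in finitely many compact $C^1$ hypersurfaces, possibly with boundary, whose tangent hyperplanes contain no unstable plane.

An *$n$-cylinder* is the set of initial points of the regular orbits with a given itinerary of length $n$. Let $\mathcal D_n$ be the largest number of $n$-cylinders whose closures have a common point. Set
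$$h_b=\limsup\frac1n\log\mathcal D_n,\qquad f_{\max}=\limsup\frac1n\log\sup_\gamma w(\gamma),$$
where $\gamma$ is a regular orbit of length $n$. Finally, suppose that the $DT_i$ expand vectors of $\mathbf C^u$ by less than $e^{\bar\chi_u}$.

**Proposition 5.3 (Criteria for a boundary bound).** *Assume that $\partial$ is transversal.*

*(a) Let $f=\log|\det DT|_E|-\log|\det DT|$. If $p\ge P$, $0<\beta\le1$ and $p-\beta\chi_u\ge h_b-\chi_u$, then $(p,\beta)$ is a boundary bound.*

*(b) Let $f$ be any potential, and suppose that*
$$G=P-f_{\max}-h_b-(d_u-1)\bar\chi_u>0 .$$
*Then $(P,\min\{1,G/\bar\chi_u\})$ is a boundary bound.*

*Proof.* By transversality, the set $\{x\in W:d(x,\partial)\le t\}$ is covered by $Ct^{1-d_u}$ balls of radius $t$, uniformly in the unstable disc $W$.

Given $\eta$, take $N$ large and then $\epsilon$ small. By compactness, for $N\le\ell\le2N$ a ball of radius $C\epsilon$ meets at most $\mathcal D_\ell\le e^{(h_b+\eta)\ell}$ cylinders of length $\ell$. Subdivide the pieces of a schedule so that all but the first and the last have length in $[N,2N]$.

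Consider the admissible chains of length $k$ issued from a ball of radius $\epsilon e^{-\bar\chi_uk}$ in $W$. They remain $C\epsilon$-close for as long as their itineraries agree. Counting piece by piece, we find that
$$\text{they have at most }Ce^{(h_b+\eta)k}\text{ itineraries.}\tag{20}$$

(a) Here $wJ^u\le Ce^{C\epsilon k}$. So (20) gives $Z_k(t)\le Ce^{(h_b+2\eta)k}\,t$. For $t\le\lambda_u^{-k}$ we have $t\le t^\beta\lambda_u^{-(1-\beta)k}$, and (4) follows.

(b) Put $k_1=\min\{k,\lfloor\bar\chi_u^{-1}\log(1/t)\rfloor\}$ and $t_1=te^{\bar\chi_uk_1}\le1$. Cover the domain of integration by $Ct^{1-d_u}$ balls of radius $\epsilon t$, and apply (20) to the first $k_1$ steps. On these steps $w\le Ce^{(f_{\max}+\eta)k_1}$, by (A2) applied to each piece. For each itinerary, the image of a ball lies in an unstable disc of volume at most $Ct_1^{d_u}$.

If $k_1<k$, then $t_1$ is bounded below. In that case, label the remaining pieces as ordinary stretches. By (A4), the chains with given labels end in one unstable disc, which has bounded volume. So the remaining steps contribute at most $Ce^{(P+2\eta)(k-k_1)}$. In both cases,
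$$Z_k(t)\le Ct^{1-d_u}t_1^{d_u}\,e^{(f_{\max}+h_b)k_1+P(k-k_1)+2\eta k}=Ce^{(P+2\eta)k}e^{-Gk_1}t_1 .$$
With $\beta=\min\{1,G/\bar\chi_u\}$, we have $e^{-Gk_1}t_1\le e^{-\beta\bar\chi_uk_1}t_1^\beta=t^\beta$. ∎

**Corollary 5.4 (The Perron–Frobenius operator).** *Assume that $\partial$ is transversal and that $h_b<\chi_u$. Let $g=|\det DT|^{-1}$. Then $P\le0$, and Theorem 4.1 holds with*
$$\rho_*=\exp\big(-\min\{\alpha,\,1-h_b/\chi_u\}\,\chi\big)<1 .$$
*Suppose in addition that the $O_i$ cover $M$ up to a null set, and that $1$ is a simple eigenvalue and the only one of modulus one. Let $\mu$ be the limit of the push-forwards of normalised volume. Then, for $\theta\in C^\alpha$,*
$$\sum_{T^nx=x}\frac{\theta(x)}{|\det(\mathrm{id}-DT^n_x)|}\longrightarrow\int\theta\,d\mu\qquad\text{exponentially fast.}$$

*Proof.* Suppose that $P>0$. By Proposition 5.3(a), the boundary pressure is small. By Proposition 5.1, (13) and Theorem 4.1(b), there is an eigenvalue of modulus $e^P>1$. This contradicts Theorem 4.1(d), because $\mathcal L$ does not increase the $L^1$ norm.

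So $P\le0$, and $(0,1-h_b/\chi_u)$ is a boundary bound. The last assertion is Theorem 4.1(b), with $\Pi u=\langle u,1\rangle\mu$. ∎

### 5.3. Lozi maps

**Corollary 5.5 (Periodic points of Lozi maps).** *Let $T(x,y)=(1-a|x|+by,\,x)$ on $\mathbb R^2$, with $0<|b|<1$ and $a>1+|b|$. Suppose that $h=\limsup\frac1n\log\#\operatorname{Fix}T^n$ is positive. Put*
$$\chi_u=\log(a-|b|),\qquad\chi_s=\log\frac{a-|b|}{|b|},\qquad R=\exp\Big(-h+\frac{h\,\chi}{\log(a+|b|)}\Big).$$
*Then the inverse of the Artin–Mazur zeta function $\exp\sum_n\frac{z^n}{n}\#\operatorname{Fix}T^n$ is holomorphic in $|z|<R$, and vanishes at $e^{-h}<R$. For each $\rho>1/R$ there are finitely many $\lambda_j$ such that*
$$\#\operatorname{Fix}T^n=\sum_j\lambda_j^n+O(\rho^n).$$

Since $h\le\log2$, the radius $R$ tends to $1$ as $b\to0$ with $a$ fixed. In the limit we recover the disc of Milnor and Thurston.

*Proof.* Use the maximum norm and the cones $|v_2|\le|v_1|$ and $|v_1|\le|b||v_2|$. They satisfy Definition 3.1 with $\alpha=1$, for any rates smaller than $\chi_u$ and $\chi_s$. Any $\bar\chi_u>\log(a+|b|)$ is allowed. We pass to the limiting rates at the end.

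All periodic points satisfy $|x|,|y|\le(a-1-|b|)^{-1}$. Enclose this square in the interior of a rhombus with sides of slope $\pm2$, placed in a large torus. Let $O_\pm$ be the parts of the open rhombus on either side of $x=0$. The set $\partial$ is then transversal.

Each $T^j$ is a piecewise affine homeomorphism. So the preimage of $\partial$ under $T^j$ has at most four rays through any point. Hence $\mathcal D_n\le4n+1$, and $h_b=0$.

Take $f=0$. The orbit of a point of $\operatorname{Fix}T^n$ is a limit of regular orbits of length $n$ with a common itinerary. The point is the unique fixed point of the corresponding affine map, so distinct points get distinct itineraries. Therefore $P\ge h>0$. By Proposition 5.3(b) the boundary pressure is small, and Proposition 5.1 gives $P=h$. The inequality $P\le0$ of Corollary 5.4, for the potential used there, gives $h\le\bar\chi_u$. So $(h,h/\bar\chi_u)$ is a boundary bound, and Corollary 5.2 proves the statement for the regular periodic points.

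It remains to count the periodic orbits which meet $\partial$. Shift such an orbit so that it lies on $\partial$ at time $j=\lceil\vartheta n/(1+\vartheta)\rceil$, and approximate it by a regular orbit as above. Apply Sublemma 4.3(i) with the single window of centre $j$ and level $n-j$. It shows that there are $O(n\,e^{\eta n}\rho_*^n)$ such points for every $\eta>0$. They do not affect the conclusion. ∎

## Appendix A. Standard facts on hyperbolic chains

In charts centred along a chain, the maps $\tau_\xi T_i$ are small $C^1$ perturbations of a uniformly hyperbolic sequence of linear maps. The following statements are the usual consequences of the graph transform and of shadowing; see [KH, §§6.2, 18.1, 19.1]. The constants depend only on $T$ and $f$. We use them for chains which stay much closer than $r_0$ to their domains, with kicks much smaller than $r_0$.

**(A1)** Two $r_0$-close chains of length $n$ with the same kicks satisfy
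$$d(x_j,x_j')\le C\big(\lambda_s^j\,d(x_0,x_0')+\lambda_u^{j-n}\,d(x_n,x_n')\big).$$
The first term can be omitted if they start on the same horizontal plaque, and the second if they end on the same vertical plaque. If both conditions hold, or if both chains are closed, they coincide.

**(A2)** Stable planes pulled back along two $r_0$-close chains satisfy
$$d(E_j,E_j')\le C\sum_{l=j}^n\Big(\frac{\lambda_s}{\lambda_u}\Big)^{l-j}\big(d(x_l,x_l')^\alpha+|\xi_l-\xi_l'|\big)+C\Big(\frac{\lambda_s}{\lambda_u}\Big)^{n-j}d(E_n,E_n').$$
Consequently, $w$ and $J^s$ change by a bounded factor if we change $E_n$, split a chain in two, or pass to an $r_0$-close chain with the same kicks before the last step.

**(A3)** Consider a closed chain, or a chain from a horizontal plaque to a vertical plaque with endpoints away from their edges. Change its kicks by at most a small $\delta$. Then there is a unique $r_0$-close chain of the same kind with the new kicks, and it is $C\delta$-close to the original one.

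**(A4)** Given a chain of length $j$, there is an unstable disc $W$ of radius $r_0$ centred at $x_j$ with the following property. For $r\ll r_0$, every $r$-close chain with the same kicks ends within $Cr\lambda_s^j$ of $W$. If the chains start on a common horizontal plaque or unstable disc, $W$ can be chosen to contain their endpoints.

**(A5)** Let $\gamma$ have length $k$, and let $r\ll r_0$. Let $W$ be an unstable disc of radius $r_0$, centred near $x_0$ and passing within $t\le r/C$ of $x_0$. Then some subset of $W$, lying within $C(t+r\lambda_u^{-k})$ of $x_0$, has the following properties. Its chains with the itinerary and kicks of $\gamma$ are $r$-close to $\gamma$, and its image at time $k$ is a disc of radius $r/C$.

## References

[AS] A. Arbieto, D. Smania, *Transfer operators and atomic decomposition*, arXiv:1903.06943.

[Ba1] V. Baladi, *The quest for the ultimate anisotropic Banach space*, J. Stat. Phys. 166 (2017); correction, 170 (2018).

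[Ba2] V. Baladi, *Characteristic functions as bounded multipliers on anisotropic spaces*, Proc. Amer. Math. Soc. 146 (2018).

[BC] V. Baladi, R. Castorrini, *Thermodynamic formalism for piecewise expanding maps in finite dimension*, arXiv:2304.05910.

[BG1] V. Baladi, S. Gouëzel, *Good Banach spaces for piecewise hyperbolic maps via interpolation*, Ann. Inst. H. Poincaré Anal. Non Linéaire 26 (2009).

[BG2] V. Baladi, S. Gouëzel, *Banach spaces for piecewise cone-hyperbolic maps*, J. Mod. Dyn. 4 (2010).

[BK] V. Baladi, G. Keller, *Zeta functions and transfer operators for piecewise monotone transformations*, Comm. Math. Phys. 127 (1990).

[BT] V. Baladi, M. Tsujii, *Dynamical determinants and spectrum for hyperbolic diffeomorphisms*, Contemp. Math. 469 (2008).

[BKu] J. Bricmont, A. Kupiainen, *High temperature expansions and dynamical systems*, Comm. Math. Phys. 178 (1996).

[Bu] J. Buzzi, *Maximal entropy measures for piecewise affine surface homeomorphisms*, Ergodic Theory Dynam. Systems 29 (2009).

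[BuK] J. Buzzi, G. Keller, *Zeta functions and transfer operators for multidimensional piecewise affine and expanding maps*, Ergodic Theory Dynam. Systems 21 (2001).

[BPS] J. Buzzi, F. Paccaut, B. Schmitt, *Conformal measures for multidimensional piecewise invertible maps*, Ergodic Theory Dynam. Systems 21 (2001).

[BS] J. Buzzi, O. Sarig, *Uniqueness of equilibrium measures for countable Markov shifts and multidimensional piecewise expanding maps*, Ergodic Theory Dynam. Systems 23 (2003).

[Ch] N. Chernov, *Statistical properties of piecewise smooth hyperbolic systems in high dimensions*, Discrete Contin. Dyn. Syst. 5 (1999).

[De] M. Demers, *Uniqueness and exponential mixing for the measure of maximal entropy for piecewise hyperbolic maps*, Discrete Contin. Dyn. Syst. 41 (2021).

[DL] M. Demers, C. Liverani, *Stability of statistical properties in two-dimensional piecewise hyperbolic maps*, Trans. Amer. Math. Soc. 360 (2008).

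[Ka] A. Katok, *Lyapunov exponents, entropy and periodic orbits for diffeomorphisms*, Publ. Math. IHÉS 51 (1980).

[KH] A. Katok, B. Hasselblatt, *Introduction to the Modern Theory of Dynamical Systems*, Cambridge University Press, 1995.

[Ki] A. Kitaev, *Fredholm determinants for hyperbolic diffeomorphisms of finite smoothness*, Nonlinearity 12 (1999).

[LT] C. Liverani, M. Tsujii, *Zeta functions and dynamical systems*, Nonlinearity 19 (2006).

[MT] J. Milnor, W. Thurston, *On iterated maps of the interval*, Lecture Notes in Math. 1342 (1988).

[Ru] D. Ruelle, *Zeta-functions for expanding maps and Anosov flows*, Invent. Math. 34 (1976).

[Y] L.-S. Young, *Statistical properties of dynamical systems with some hyperbolicity*, Ann. of Math. 147 (1998).
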